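\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Tri}{\mathcal{T}}
\newcommand{\TM}{\mathcal{M}}
\newcommand{\zot}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\add}{\mathrel{{+}{=}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\comp}{comp}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\title{On the Conjugacy Problem of Reversible One-Sided Cellular Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reversible one-sided cellular automata are the automorphisms of one-sided full shifts. We prove that over every fixed alphabet with at least three letters, no algorithm separates the following two kinds of pairs of such automata:
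\begin{enumerate}[(i)]
\item the first has positive entropy and the second is periodic;
\item both are periodic, and they are conjugate by a cellular automaton.
\end{enumerate}
Hence conjugacy, being a factor and being a subsystem are undecidable for them, whether or not the maps involved must commute with the shift. This answers a question of Jalonen and Kari. The bound on the alphabet is optimal, and all pairs can be taken from one finitely generated group.

The construction also shows that periodicity of reversible one-sided cellular automata is undecidable. It follows that the finiteness problem for automaton groups is undecidable.
\end{abstract}

\section{Introduction}

A cellular automaton is given by a finite table, yet little about its long-term behavior can be read from that table. In dimension one, reversibility is decidable \cite{AP}, but nilpotency is not \cite{Kari92}. Restricting to reversible two-sided automata does not help in general: periodicity \cite{KO} and having zero entropy \cite{Hotanen} are undecidable for them.

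The conjugacy problem asks whether two cellular automata are the same dynamical system up to a change of coordinates. In the strong variant the change of coordinates must itself be a cellular automaton. Epperlein \cite{Epperlein} showed that conjugacy of periodic one-dimensional automata is decidable. Jalonen and Kari \cite{JK} showed that, among one-dimensional one-sided automata, pairs with different entropies are recursively inseparable from strongly conjugate pairs of zero entropy. Their automata are irreversible. They obtained a reversible version in dimension two, and asked what happens for reversible automata in dimension one, both two-sided and one-sided. Salo \cite{Salo} settled the two-sided question, even inside a finitely generated group, though without the entropy separation. Gajardo and Salo \cite{GS} adapted his method to time-symmetry. Both of these proofs simulate Turing machine heads that move in two directions, so they do not apply to one-sided automata.

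In a reversible one-sided automaton information travels only to the left, and this is so both forwards and backwards in time. Jalonen and Kari point out that this class lacks undecidable problems from which to start a reduction. The natural candidate is periodicity. Delacourt and Ollinger \cite{DO} connected it to the finiteness problem for automaton groups, raised by Grigorchuk, Nekrashevych and Sushchanskii \cite{GNS}. They also proved an undecidability result about the orbit of one given configuration. Finiteness is undecidable for automaton semigroups \cite{Gil14}, and so is the order problem in automaton groups \cite{Gil18,BM}. To our knowledge, both the finiteness problem for groups and the one-sided periodicity problem have remained open.

In Section \ref{sec:one} we prove the inseparability theorem of Jalonen and Kari for reversible one-sided automata over any fixed alphabet of at least three letters (Theorem \ref{thm:main}). Over two letters there are only two such automata \cite{Hedlund}, so this is the whole range. We then show that one finitely generated group suffices (Theorem \ref{thm:fg}), and that periodicity and the finiteness problem for automaton groups are undecidable (Theorem \ref{thm:per} and Corollary \ref{cor:groups}). Section \ref{sec:high} treats higher dimensions.

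The tools are prepared in Section \ref{sec:tri}. We build a tower of automata in which each one simulates the next. Self-simulation with address and age fields goes back to G\'acs \cite{Gacs}, and our self-reference follows the fixed-point method of Durand, Romashchenko and Shen \cite{DRS}. Guillon and Zinoviadis used this method with reversible partial rules, see \cite{Zin}. Our rules must be reversible on all configurations, so we cannot assume that any workspace is blank. We therefore compute with bits of unknown content and restore them afterwards. This idea comes from reversible and catalytic computation \cite{BC,Barenco,Buhrman}, and Salo \cite{SaloU} used related commutator arguments for two-sided automata. What we add is that the whole simulation can be done with information moving in one direction, and that it can be expressed through group homomorphisms. The latter makes a separate analysis of malformed configurations unnecessary.

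\section{Preliminaries}

\subsection{Symbolic dynamics}

We have $0\in\NN$, and $\MM$ stands for $\NN$ or $\ZZ$. Intervals are intervals of integers. In a product $fg$ of maps, $g$ is applied first. For a finite alphabet $A$, the \emph{full shift} $A^\MM$ carries the product topology and the \emph{shift map} $\sigma(x)_i=x_{i+1}$.

A \emph{dynamical system} $(X,f)$ is a compact metric space with a continuous self-map. A \emph{homomorphism} from $(X,f)$ to $(Y,g)$ is a continuous map $H:X\to Y$ with $Hf=gH$. If there is a surjective one, $g$ is a \emph{factor} of $f$. If there is an injective one, $f$ is a \emph{subsystem} of $g$. If there is a bijective one, $f$ and $g$ are \emph{conjugate}. We write $h(f)$ for topological entropy, with logarithms in base two.

\begin{proposition}[see \cite{Kurka}]\label{prop:entropy}
If $g$ is a factor or a subsystem of $f$, then $h(g)\le h(f)$. For $k\geq1$ we have $h(f^k)=k\,h(f)$.
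\end{proposition}

\subsection{Cellular automata}

A \emph{cellular automaton} is a continuous map $F:A^\MM\to A^\MM$ that commutes with $\sigma$. Equivalently, it is given by a local rule \cite{Hedlund}, and this is how it is presented to algorithms. It is \emph{one-sided} if $\MM=\NN$. In that case $F(x)_i$ is a function of $x_i,\dots,x_{i+r}$ for some \emph{radius} $r$.

A bijective cellular automaton is called \emph{reversible}. Its inverse is a cellular automaton on the same space, so the reversible automata form a group $\Aut(A^\MM)$. An automaton is \emph{periodic} if it has finite order in this group. Periodic automata have zero entropy. We speak of \emph{strong} conjugacy, factors and subsystems when the homomorphism commutes with $\sigma$.

\subsection{Turing machines}

The letter $\TM$ denotes a Turing machine with a binary tape. It is started on the empty tape, and if it halts then it outputs $0$ or $1$. Two sets are \emph{recursively inseparable} if no recursive set contains one of them and is disjoint from the other.

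\begin{proposition}[see \cite{Rogers}]\label{prop:insep}
The set of machines that output $0$ and the set of machines that output $1$ are recursively inseparable.
\end{proposition}

A \emph{recognizer} is a deterministic machine with a read-only binary input between two end markers, and one binary work tape. Before halting it clears the work tape and returns its heads, so it has a single accepting configuration. A halting configuration counts as its own successor.

An \emph{$n$-configuration} is one whose state, two head positions and work tape contents each fit in $\lfloor n/4\rfloor$ bits. We write it as a string of $n$ bits, and hence as a number in $[0,2^n)$. A recognizer is \emph{$n$-small} on an input if it halts and visits only $n$-configurations. It then halts in fewer than $2^n$ steps.

We use the standard facts that addition, subtraction, multiplication and comparison of binary numbers are computable in logarithmic space, and that a composition of two functions computable in logarithmic space is again such a function \cite{AB}.

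\section{Triangular maps}\label{sec:tri}

It is convenient to work with maps on bits that commute only with a power of the shift. We first show how to turn them into cellular automata. After an example with positive entropy, we give the two halves of the simulation: a clock that runs a program, and a program that carries out one step of another clocked program.

\subsection{Preliminary results about triangular maps}

Let $B=\{0,1\}$, with arithmetic modulo two. A map $\Phi:B^\ZZ\to B^\ZZ$ is \emph{triangular} if there are $r\in\NN$ and functions $\varphi_i:B^r\to B$ such that
\[
\Phi(x)_i=x_i+\varphi_i(x_{i+1},\dots,x_{i+r})\quad\text{and}\quad\varphi_i(0,\dots,0)=0
\]
for all $i\in\ZZ$. Compositions of triangular maps are triangular. Let $\Tri_m$ be the group of bijections $\Phi$ that commute with $\sigma^m$ and for which both $\Phi$ and $\Phi^{-1}$ are triangular. Note that $\Tri_m\subseteq\Tri_{km}$.

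For a finite or infinite interval $I$, define $\Phi^I:B^I\to B^I$ as follows: extend the argument by zeros, apply $\Phi$, and restrict to $I$.

\begin{proposition}\label{prop:restrict}
For $\Phi,\Psi\in\Tri_m$ we have $(\Phi\Psi)^I=\Phi^I\Psi^I$.
\end{proposition}
\begin{proof}
Triangular maps preserve the set of configurations that vanish to the right of $I$. On this set, the restriction of the image to $I$ depends only on the restriction of the argument to $I$.
\end{proof}

We use this repeatedly in the following way. Suppose that some positions of a configuration hold bits and are grouped into disjoint \emph{chains}. Suppose that each chain is indexed by an interval $I$, determined up to translation by multiples of $m$, and that rewriting the bits of the chains never changes the chains or their indexing. Then applying $\Phi^I$ to every chain defines an action of $\Tri_m$.

We define $h(\Phi)=h(\Phi^\NN)$. For $K\ge1$, let $\iota_K(\Phi)$ apply $\Phi$ to the subsequence $(x_{Kk})_{k\in\ZZ}$ and leave all other bits unchanged. Then $\iota_K:\Tri_m\to\Tri_{Km}$ is an injective homomorphism, and $h(\iota_K(\Phi))\ge h(\Phi)$ by Proposition \ref{prop:entropy}.

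\begin{proposition}\label{prop:embed}
Let $|A|\ge3$, or let $|A|=2$ and $\MM=\ZZ$. For every $m$ there is an injective homomorphism $\Phi\mapsto\widehat\Phi$ from $\Tri_m$ to $\Aut(A^\MM)$ with $h(\widehat\Phi)\ge h(\Phi)$. A local rule of $\widehat\Phi$ can be computed from $m$ and $\Phi$.
\end{proposition}
\begin{proof}
Let $|A|\ge3$. Assume that $B\subset A$, and call the other letters separators. A position $i$ has \emph{phase} $j\in[0,m)$ if the $m-j$ letters starting at $i$ are bits and the next letter is a separator. If $i$ has phase $j<m-1$, join it to $i+1$, which has phase $j+1$. If $i$ has phase $m-1$, join it to $i+2$ provided that $i+2$ has phase $0$. The connected components are our chains, indexed in accordance with their phases. They depend only on the locations of the separators.

Let $\widehat\Phi$ apply $\Phi^I$ to every chain. The new letter at $i$ is determined by boundedly many letters from $i$ onwards, by a rule independent of $i$. So $\widehat\Phi$ is a cellular automaton for either choice of $\MM$, and $\Phi\mapsto\widehat\Phi$ is a homomorphism by Proposition \ref{prop:restrict}.

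Fix a separator $\#$. The configurations in $(B^m\#)^\NN$, extended to the left by $\#$ if $\MM=\ZZ$, form a subsystem on which $\widehat\Phi$ acts as $\Phi^\NN$. This gives the entropy bound. It also gives injectivity, since $\Phi^\NN$ determines $\Phi$.

For $A=B$ and $\MM=\ZZ$, encode $w\in B^m$ as $110\,w_00\,w_10\cdots w_{m-1}0$. Distinct occurrences of codewords cannot overlap, because a codeword ends in $0$ and contains $11$ only at its start. Rewriting the bits $w_j$ therefore neither destroys nor creates occurrences. Take as chains the bits $w_j$ in maximal runs of adjacent codewords, and argue as before.
\end{proof}

\subsection{Example: A program with positive entropy}\label{sec:example}

Fix a \emph{period} $P\ge3$. For $q,q'\in(p,p+P)$, the \emph{gate} $[p;q,q']$ is the map that performs
\[
x_{p+kP}\add x_{q+kP}\,x_{q'+kP}\qquad\text{for all }k\in\ZZ.
\]
It is an involution in $\Tri_P$. We write $[p;q]$ for $[p;q,q]$, which adds $x_q$ to $x_p$. The \emph{instructions} are $\id$ and the gates $[p;p+1]$ and $[p;p+1,p+2]$, where $p$ matters only modulo $P$. A \emph{program} is a finite sequence $g=(g_0,\dots,g_{T-1})$ of instructions, and its \emph{value} is $\val(g)=g_{T-1}\cdots g_0$. Whenever we list gates separated by commas, they are applied from left to right.

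Let $P$ be even. Consider the program that lists $[p;p+1]$ first for all even $p\in[0,P)$ and then for all odd $p\in[0,P)$. Its value $\zot$ is given by
\[
\zot(x)_i=\begin{cases}x_i+x_{i+1},&\text{if $i$ is even,}\\ x_i+x_{i+1}+x_{i+2},&\text{if $i$ is odd.}\end{cases}
\]

\begin{proposition}\label{prop:Z}
We have $h(\zot)\ge1$.
\end{proposition}
\begin{proof}
By induction on $t\ge1$, the bit $\zot^t(x)_0$ equals $x_{2t-1}$ plus a linear combination of $x_0,\dots,x_{2t-2}$. By choosing $x_0,x_1,x_3,x_5,\dots$ in turn, we can make $(\zot^t(x)_0)_{t\in\NN}$ any sequence of bits. So the full shift $(B^\NN,\sigma)$ is a factor of $\zot^\NN$.
\end{proof}

\subsection{Running a program with a clock}

Fix $a,b\ge1$ and $3\le P\le2^a$, and put $T=2^b$ and $m=a+b+2$. Cut $\ZZ$ into \emph{cells} $[im,(i+1)m)$. From left to right, cell $i$ holds
\begin{itemize}
\item a \emph{data bit} $d_i$,
\item an \emph{age} $t_i\in\ZZ/T\ZZ$, written in $b$ bits with the most significant bit first,
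\item an \emph{address} $p_i$, written in $a$ bits, and
\item a \emph{switch} $e_i\in B$.
\end{itemize}
A cell is \emph{live} if $e_i=1$ and $p_i<P$. Cell $i$ is \emph{linked} to cell $i+1$ if both are live, $t_i=t_{i+1}$, and $p_{i+1}\equiv p_i+1\pmod P$. A \emph{segment} is a maximal interval of live cells in which consecutive cells are linked. The data bits of a segment form a chain, indexed in accordance with the addresses modulo $P$.

Let $U$ add $e_i$ to $t_i$ in every cell. Under $U$ or $U^{-1}$, whether an age bit flips depends only on the less significant age bits and the switch, and nothing flips if the switch is $0$. Thus $U\in\Tri_m$. The map $U$ preserves the segments.

Let $\Psi=(\Psi_t)_{t\in\ZZ/T\ZZ}$ be a tuple of elements of $\Tri_P$. Let $\langle\Psi\rangle$ apply $\Psi_t^I$ to the data bits of every segment of age $t$. The change in $d_i$ is determined by the other fields of cell $i$ and by boundedly many cells to its right, and it is zero if $e_i=0$. So $\langle\Psi\rangle$ is triangular. By Proposition \ref{prop:restrict} and the definition of $U$,
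\begin{equation}\label{eq:wreath}
\langle\Psi\rangle\langle\Psi'\rangle=\langle(\Psi_t\Psi'_t)_t\rangle,\qquad
\langle\Psi\rangle\,U=U\,\langle(\Psi_{t+1})_t\rangle .
\end{equation}
In particular $\langle\Psi\rangle\in\Tri_m$. The homomorphism $\Psi\mapsto\langle\Psi\rangle$ is injective, as one sees from bi-infinite segments.

For a program $g$ of period $P$ and length $T$, define the \emph{clocked program}
\[
C(g)=U\langle g\rangle\in\Tri_m .
\]

\begin{proposition}\label{prop:clock}
Let $g$ and $g'$ be programs of period $P$ and length $T$.
\begin{enumerate}[(a)]
\item We have $\ord C(g)=T\cdot\ord\val(g)$, where infinite orders are allowed.
\item If $\val(g)$ and $\val(g')$ are conjugate in $\Tri_P$, then $C(g)$ and $C(g')$ are conjugate in $\Tri_m$.
\item We have $h(C(g))\ge h(\val(g))/T$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Looking at the ages, we see that $C(g)^k=\id$ forces $T\mid k$. By \eqref{eq:wreath},
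\[
C(g)^T=\langle(g_{t+T-1}\cdots g_{t+1}g_t)_t\rangle,
\]
with indices modulo $T$. Every entry of this tuple is conjugate to $\val(g)$.

(b) Let $\val(g')=\Psi_0\val(g)\Psi_0^{-1}$, and define $\Psi_{t+1}=g'_t\Psi_tg_t^{-1}$ for $t\in[0,T)$. Then $\Psi_T=\val(g')\Psi_0\val(g)^{-1}=\Psi_0$, so the recursion holds with indices modulo $T$. By \eqref{eq:wreath},
\[
\langle\Psi\rangle C(g)=U\langle(\Psi_{t+1}g_t)_t\rangle=U\langle(g'_t\Psi_t)_t\rangle=C(g')\langle\Psi\rangle .
\]

(c) Consider the one-sided configurations with $e_i=1$, $t_i=0$ and $p_i=i\bmod P$ for all $i\in\NN$. On them $C(g)^T$ acts as $\val(g)^\NN$ on the data bits. Apply Proposition \ref{prop:entropy}.
\end{proof}

To simulate $C(g)$, we split it into maps that each change one bit in every third cell. Number the bits of a cell from $0$ to $m-1$, and let $j\in[0,b]$. Let $w\in B^{3m-j-1}$ consist of the bits that follow bit $j$ of a cell, up to the end of the second cell after it. The length of $w$ determines $j$. Define $f_g(w)\in B$ as follows.
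\begin{itemize}
\item For $j=0$, let $t$ and $p$ be the age and address of the first cell. Put $f_g(w)=1$ in two cases, and $f_g(w)=0$ otherwise. In the first case $g_t=[p;p+1]$, the first cell is linked to the second, and the second data bit is $1$. In the second case $g_t=[p;p+1,p+2]$, both pairs of consecutive cells are linked, and the second and third data bits are $1$.
\item For $j\in[1,b]$, let $f_g(w)$ be the product of the age bits of the first cell that lie to the right of bit $j$. The empty product is $1$.
\end{itemize}
For $\kappa\in\{0,1,2\}$, the \emph{stage} $E_{j,\kappa}\in\Tri_{3m}$ adds $e_if_g(w)$ to bit $j$ of every cell $i\equiv\kappa\pmod3$, where $w$ is read after that bit.

\begin{proposition}\label{prop:stages}
We have $\langle g\rangle=E_{0,2}E_{0,1}E_{0,0}$. Applying all stages in the lexicographic order of $(j,\kappa)$ gives $C(g)$.
\end{proposition}
\begin{proof}
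A cell consults data bits only if the instruction for its age acts at its address. The cells it consults then have the same age and other addresses, so their data bits do not change. Hence the three stages with $j=0$ have the same effect as the simultaneous update $\langle g\rangle$. The remaining stages update the age bits starting from the most significant one. Each therefore reads the old values of the less significant bits, and together they give $U$.
\end{proof}

\subsection{Simulating a clocked program}

For $n\ge12$ put
\[
m_n=12n+2,\qquad T_n=2^{8n},\qquad K_n=2^{2n+3},\qquad P_n=3K_nm_{n+1}.
\]
Then $2P_n\le2^{4n}$ and $3m_{n+1}<2^n$. A program \emph{of level $n$} has period $P_n$ and length $T_n$. We clock it with $a=4n$ and $b=8n$, which gives an element of $\Tri_{m_n}$.

\begin{proposition}\label{prop:compile}
To each $n\ge12$, each code $z$ of a recognizer and each binary word $u$, one can assign a program $\comp(z,u,n)$ of level $n$ with the following properties.
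\begin{enumerate}[(a)]
\item Its instruction number $t$ is computable from $(z,u,1^n,t)$ in logarithmic space.
\item Let $g$ be a program of level $n+1$. Suppose that for every $w$ in the domain of $f_g$, the recognizer $z$ is $n$-small on $uw$ and accepts it exactly when $f_g(w)=1$. Then
\[
\val(\comp(z,u,n))=\iota_{K_n}(C(g)).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Write $m=m_{n+1}$, $K=K_n$ and $P=P_n$. Each sequence of gates in Steps 1 and 2 stays within an interval of length $P$. The translates of this interval by multiples of $P$ are disjoint, so it suffices to check the effect on one of them.

\medskip
\textbf{Step 1: long gates.} For $p<q$, let $W(p,q)$ be the descending run of instructions followed by the ascending run:
\[
[q-1;q],\,[q-2;q-1],\,\dots,\,[p;p+1],\qquad [p+1;p+2],\,\dots,\,[q-1;q].
\]
The descending run replaces $x_i$ by $x_i+\dots+x_q$ for each $i\in[p,q)$. The ascending run restores these bits, except for $x_p$. So $W(p,q)$ adds $x_{p+1}+\dots+x_q$ to $x_p$. Let $W(p,p)$ be empty. Then $W(p,q),W(p,q-1)$ has value $[p;q]$ and consists of at most four runs.

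Now let $q,q'\ge p+3$, possibly equal. Put $X=[p;p+1,p+2]$, $Y=[p+1;q]$ and $Y'=[p+2;q']$. The sequence
\[
X,\,Y,\,X,\,Y',\,X,\,Y,\,X,\,Y'
\]
restores $\alpha=x_{p+1}$ and $\alpha'=x_{p+2}$. To $x_p$ it adds
\[
\alpha\alpha'+(\alpha+x_q)\alpha'+(\alpha+x_q)(\alpha'+x_{q'})+\alpha(\alpha'+x_{q'})=x_qx_{q'}.
\]
Its value is therefore $[p;q,q']$. In particular, we have written as a program every gate whose positions are multiples of $4$.

\medskip
\textbf{Step 2: one stage.} Fix $j\in[0,8(n+1)]$ and $\kappa\in\{0,1,2\}$, and put $k=\kappa m+j$. The map $\iota_K(E_{j,\kappa})$ changes the \emph{target} bit at position $y=Kk$. It reads $w$ from the positions $K(k+1),\dots,K(\kappa m+3m-1)$. One of these, $q_e=K(\kappa m+m-1)$, holds the switch $e$ of the cell of the target.

We use the gap between the target and $w$ as workspace. For $\tau,c\in[0,2^n)$ define the \emph{node}
\[
\nu(\tau,c)=y+4\,(2^{2n}-2^n\tau-c)\in[y+4,\;y+K/2].
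\]
Here $\tau$ stands for a time and $c$ for an $n$-configuration of $z$ on the input $uw$. The nodes are distinct, and nodes with later times lie further to the left. The target, the nodes and the positions of $w$ are multiples of $4$ in $[y,y+P)$. We assume nothing about the initial contents of the nodes.

To each $\tau<2^n-1$ and each $c$ we attach at most three gates. Suppose that $c$ scans a bit of $w$, stored at position $q$. Let $c_0$ and $c_1$ be its successors when that bit is $0$ and $1$. The gates are
\[
[\nu(\tau+1,c_0);\nu(\tau,c)],\quad
[\nu(\tau+1,c_0);\nu(\tau,c),q],\quad
[\nu(\tau+1,c_1);\nu(\tau,c),q].
\]
If $c$ scans a letter of $u$ or an end marker and has successor $c'$, we use only the gate $[\nu(\tau+1,c');\nu(\tau,c)]$. We omit every gate for which $c$ or the successor in question is not a valid $n$-configuration. In all cases the gates add the content of $\nu(\tau,c)$ to the node at time $\tau+1$ of the actual successor of $c$, if that node exists, and do nothing else.

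Let $S$ list all these gates in increasing order of $(\tau,c)$. Let $c_{\rm in}$ and $c_{\rm acc}$ be the initial and the accepting configuration. For fixed $w$, the action of $S$ on the nodes is linear. So the content of $\nu(2^n-1,c_{\rm acc})$ after $S$ is a linear form $\lambda$ in the initial contents of the nodes.

To find the coefficient of $\nu(0,c_{\rm in})$ in $\lambda$, set this node to $1$ and all other nodes to $0$. Under the hypothesis of (b), $S$ then marks exactly the nodes on the run of $z$ on $uw$. The coefficient is therefore $f_g(w)$.

Let $Q$ consist of $S$, then the gate $[y;\nu(2^n-1,c_{\rm acc})]$, then $S$ in reverse order. Gates are involutions, so $Q$ adds $\lambda$ to the target and restores everything else. Let $D=[\nu(0,c_{\rm in});q_e]$. The sequence
\[
Q,\,D,\,Q,\,D
\]
adds to the target two values of $\lambda$, at arguments that differ by $e$ in the node $\nu(0,c_{\rm in})$. Their sum is $e\,f_g(w)$. All other bits are restored. Thus this sequence has value $\iota_K(E_{j,\kappa})$ on every configuration.

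\medskip
\textbf{Step 3: the whole program.} List the sequences of Step 2 in the lexicographic order of $(j,\kappa)$, and expand each gate as in Step 1. The resulting program depends only on $z$, $u$ and $n$. Proposition \ref{prop:stages} gives (b).

It remains to pad the program with identity instructions so that it is easy to index. We cut the binary expansion of the index $t$ into the following counters, from the most significant to the least significant.
\begin{center}
\begin{tabular}{ll}
counter & bits\\\hline
$j$ and $\kappa$ & $n+2$\\
one of the eight parts of $Q,D,Q,D$ & $3$\\
$\tau$, $c$, and one of the gates attached to them & $2n+2$\\
one of the eight parts $X,Y,X,Y',X,Y,X,Y'$ & $3$\\
one of the four runs & $2$\\
a position in $[0,2P)$ & $4n$
\end{tabular}
\end{center}
These take $7n+12\le8n$ bits, and we require the remaining bits of $t$ to be zero. A part that is a single gate or instruction uses the first value of the counters that it does not need. A reversed list or a descending run reads its counters complemented. Every index that is unused, out of range or assigned to an omitted gate gives $\id$.

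Finding instruction number $t$ now takes one lookup in the transition table of $z$ and a bounded number of arithmetic operations and comparisons on numbers of $O(n)$ bits. This proves (a).
\end{proof}

\section{One-dimensional case}\label{sec:one}

We now stack the simulations into a tower whose height and top level are decided by a Turing machine. This gives the main theorem. Afterwards we restrict it to a finitely generated group and turn to periodicity.

\subsection{Conjugacy of reversible one-sided cellular automata}

\begin{proposition}\label{prop:tower}
From a Turing machine $\TM$ one can compute a number $P$ and two programs of period $P$ whose values $V_0,V_1\in\Tri_P$ satisfy the following.
\begin{enumerate}[(a)]
\item If $\TM$ does not halt, then $V_0$ has infinite order.
\item If $\TM$ halts, then $V_0$ has finite order.
\item If $\TM$ outputs $0$, then $V_0$ and $V_1$ are conjugate in $\Tri_P$.
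\item If $\TM$ outputs $1$, then $h(V_1)>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider triples $\pi=(z,\TM,\beta)$, where $z$ is the code of an arbitrary recognizer and $\beta\in B$. Let $u(\pi,n)$ be a standard self-delimiting binary encoding of $(\pi,1^n)$, of length $O(|\pi|+n)$. For $n\ge12$ define a program $g(\pi,n)$ of level $n$ by cases.
\begin{enumerate}
\item If $\TM$ does not halt within $\log_2n$ steps, let
\[
g(\pi,n)=\comp(z,u(\pi,n+1),n).
\]
\item If $\TM$ outputs $1$ within $\log_2n$ steps and $\beta=1$, let $g(\pi,n)$ be the program for $\zot$ from Section \ref{sec:example}, padded at the end with identities.
\item Otherwise let $g(\pi,n)$ consist of identities only.
\end{enumerate}
Instruction number $t$ of $g(\pi,n)$ is computable from $(\pi,1^n,t)$ in logarithmic space. Indeed, $\log_2n$ steps of $\TM$ can be simulated in that space, case 1 is Proposition \ref{prop:compile}(a), and the other two cases are immediate.

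Evaluating $f_{g(\pi,n)}(w)$ takes one such instruction and a few comparisons. Hence there is a single recognizer $R$, working in logarithmic space, that accepts $u(\pi,n)w$ exactly when $f_{g(\pi,n)}(w)=1$. The definition of $R$ is not circular. For $R$, the code $z$ is a part of the input, in which it looks up one transition.

Now let $z$ be the code of $R$ itself, and put $\pi_\beta=(z,\TM,\beta)$. If $n\ge|\pi_\beta|$, the inputs $u(\pi_\beta,n+1)w$ have length $O(n)$, so $R$ uses space $O(\log n)$ on them. The implied constants do not depend on $\TM$. Thus there is an absolute constant $n_*\ge12$ such that $R$ is $n$-small on all these inputs whenever
\[
n\ge n_0:=\max(n_*,|\pi_0|,|\pi_1|).
\]

Write $V_\beta(n)=\val(g(\pi_\beta,n))$. If $n\ge n_0$ and $\TM$ does not halt within $\log_2n$ steps, then Proposition \ref{prop:compile}(b) gives
\begin{equation}\label{eq:tower}
V_\beta(n)=\iota_{K_n}\big(C(g(\pi_\beta,n+1))\big).
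\end{equation}
For such $n$, Proposition \ref{prop:clock} and the properties of $\iota_{K_n}$ yield three facts:
\begin{itemize}
\item $\ord V_\beta(n)=T_{n+1}\cdot\ord V_\beta(n+1)$;
\item if $V_0(n+1)$ and $V_1(n+1)$ are conjugate in $\Tri_{P_{n+1}}$, then $V_0(n)$ and $V_1(n)$ are conjugate in $\Tri_{P_n}$;
\item if $h(V_1(n+1))>0$, then $h(V_1(n))>0$.
\end{itemize}

We take $P=P_{n_0}$ and the programs $g(\pi_\beta,n_0)$, so that $V_\beta=V_\beta(n_0)$. These are computable from $\TM$.

If $\TM$ does not halt, the first fact holds for all $n\ge n_0$. Then $\ord V_0\ge T_{n_0+1}\cdots T_n$ for every $n>n_0$, which proves (a).

If $\TM$ halts, let $N\ge n_0$ be least such that it halts within $\log_2N$ steps. Then $V_0(N)=\id$. Moreover $V_1(N)=\id$ if the output is $0$, and $V_1(N)=\zot$ if the output is $1$. Recall that $h(\zot)>0$ by Proposition \ref{prop:Z}. Descending from $N$ to $n_0$ with the three facts gives (b), (c) and (d).
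\end{proof}

\begin{theorem}\label{thm:main}
Fix an alphabet $A$ with $|A|\ge3$ and let $\MM=\NN$, or fix $A$ with $|A|\ge2$ and let $\MM=\ZZ$. The following sets of pairs $(F,G)$ of reversible cellular automata on $A^\MM$ are recursively inseparable:
\begin{enumerate}[(i)]
\item pairs in which $F$ has positive entropy and $G$ is periodic, and
\item pairs in which $F$ and $G$ are periodic and strongly conjugate.
\end{enumerate}
\end{theorem}
\begin{proof}
Given $\TM$, compute $F_\TM=\widehat{V_1}$ and $G_\TM=\widehat{V_0}$ by Propositions \ref{prop:tower} and \ref{prop:embed}. If $\TM$ outputs $1$, this pair is in the set (i). If $\TM$ outputs $0$, it is in the set (ii). A recursive set separating (i) from (ii) would therefore contradict Proposition \ref{prop:insep}.
\end{proof}

Our two sets are contained in the corresponding sets of Jalonen and Kari, so Theorem \ref{thm:main} implies their one-dimensional theorem.

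\begin{remark}
The theorem fails for $A=\{0,1\}$ and $\MM=\NN$. In that case $\Aut(A^\MM)$ consists of the identity and the exchange of the two letters \cite{Hedlund}.
\end{remark}

\begin{corollary}\label{cor:problems}
Let $A$ and $\MM$ be as in Theorem \ref{thm:main}. For given $F,G\in\Aut(A^\MM)$, none of the following can be decided:
\begin{enumerate}
\item whether $F$ and $G$ are (strongly) conjugate;
\item whether $F$ is a (strong) factor of $G$;
\item whether $F$ is a (strong) subsystem of $G$;
\item whether $F$ has zero entropy.
\end{enumerate}
Strong conjugacy is $\Sigma^0_1$-complete.
\end{corollary}
\begin{proof}
Each property holds for all pairs in (ii). By Proposition \ref{prop:entropy}, each fails for all pairs in (i).

Strong conjugacy is recursively enumerable, since one can search for a conjugating automaton and its inverse. For hardness, let a machine $\TM'$ be given. By the recursion theorem we can compute a machine $\TM$ that runs two searches in parallel. It outputs $0$ if it first finds that $\TM'$ halts. It outputs $1$ if it first finds a strong conjugacy between $F_\TM$ and $G_\TM$. The second outcome is impossible, because the pair would then be in (i). So if $\TM'$ halts, then $\TM$ outputs $0$ and the pair is strongly conjugate. If $\TM'$ does not halt, then the second search runs forever, and the pair is not strongly conjugate.
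\end{proof}

\subsection{Restriction to a finitely generated group}

Salo \cite{Salo} found a finitely generated group of two-sided automata whose conjugacy problem stays undecidable in every larger finitely generated group of homeomorphisms. The next theorem gives such a group of one-sided automata, together with the entropy separation.

\begin{theorem}\label{thm:fg}
Let $A$ and $\MM$ be as in Theorem \ref{thm:main}. There is a group $\Gamma\le\Aut(A^\MM)$, generated by twelve involutions, for which the following sets of pairs of words in the generators are recursively inseparable:
\begin{enumerate}[(i)]
\item pairs in which the first element has positive entropy and the second is periodic, and
\item pairs of periodic elements that are conjugate in $\Gamma$.
\end{enumerate}
In particular, every finitely generated group of homeomorphisms of $A^\MM$ that contains $\Gamma$ has undecidable conjugacy problem.
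\end{theorem}
\begin{proof}
Let $\mathcal I_n$ be the group generated by the instructions of period $P_n$. We first show that if $\TM$ outputs $0$, then $V_0(n)$ and $V_1(n)$ are conjugate in $\mathcal I_n$ for all $n\in[n_0,N]$. This is clear for $n=N$. Suppose that it holds for $n+1$. By \eqref{eq:tower} and the proof of Proposition \ref{prop:clock}(b), the elements $V_0(n)$ and $V_1(n)$ are conjugate by $\iota_{K_n}(\langle\Psi\rangle)$, where every $\Psi_t$ lies in $\mathcal I_{n+1}$. By \eqref{eq:wreath}, $\langle\Psi\rangle$ is a product of maps $\langle g\rangle$ for programs $g$ of level $n+1$. Hence it is a product of stages.

A stage adds $e\,f_g(w)$ to its target. This is a sum of terms, each the product of $e$ and of some $\ell<2^n$ bits of $w$. For one term, let $q_0,\dots,q_{\ell-1}$ be the positions of these bits after applying $\iota_{K_n}$. Repeat Step 2 of Proposition \ref{prop:compile} with $S$ replaced by the gates
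\[
[\nu(\tau+1,0);\nu(\tau,0),q_\tau]\qquad(0\le\tau<\ell),
\]
and with $\nu(0,0)$ and $\nu(\ell,0)$ as the initial and accepting nodes. The result is an element of $\mathcal I_n$ that adds this term to the target. So $\iota_{K_n}(\langle\Psi\rangle)\in\mathcal I_n$, as required.

Next we remove the dependence on $P=P_{n_0}$, which is divisible by $3$. Cut $\ZZ$ into cells of five bits $(u^0_i,u^1_i,u^2_i,v_i,s_i)$, and read superscripts modulo $3$. Cell $i$ has \emph{phase} $p\in[0,P)$ if the first $1$ among $s_i,s_{i+1},\dots$ is $s_{i+P-1-p}$. Such a cell contributes the bit $u^p_i$. The chains are formed by the contributed bits in maximal intervals of cells whose phases increase by one modulo $P$. Applying $\Phi^I$ to every chain defines a homomorphism $\theta:\Tri_P\to\Tri_5$. As in Proposition \ref{prop:embed}, it is injective and does not decrease entropy.

The image under $\theta$ of an instruction other than $\id$ acts, for all $i$ at once, as
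\begin{equation}\label{eq:theta}
u^p_i\add\chi_i\,u^{p+1}_{i+1}\qquad\text{or}\qquad u^p_i\add\chi_i\,u^{p+1}_{i+1}u^{p+2}_{i+2}.
\end{equation}
Here $\chi_i$ says that cell $i$ has phase $p$ and that the cells being read belong to its chain. It is a fixed polynomial in $s_i,s_{i+1},\dots$ without constant term.

Let $\Gamma_0\le\Tri_5$ be generated by the following twelve involutions, each acting for all $i$ at once:
\begin{align*}
&u^p_i\add v_i\,u^{p+1}_{i+1},\qquad u^p_i\add v_i\,u^{p+1}_{i+1}u^{p+2}_{i+2}&&(p=0,1,2),\\
&x_i\add s_i,\qquad x_i\add y_{i+1},\qquad x_i\add s_i\,y_{i+1}&&(\{x,y\}=\{u^0,v\}).
\end{align*}
Let $\mu_i$ be a nonconstant monomial in $s_i,s_{i+1},\dots$. The commutators of $y_i\add\mu_i$ with $x_i\add y_{i+1}$ and with $x_i\add s_iy_{i+1}$ are $x_i\add\mu_{i+1}$ and $x_i\add s_i\mu_{i+1}$. By induction, $\Gamma_0$ contains $u^0_i\add\mu_i$ and $v_i\add\mu_i$ for every such monomial. So it contains $v_i\add\chi_i$. The commutators of this map with the generators in the first row give the maps \eqref{eq:theta}.

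Thus $\theta(\mathcal I_{n_0})\subseteq\Gamma_0$, and a word for the image of each instruction can be computed. Let $\Gamma$ be the image of $\Gamma_0$ under the embedding of Proposition \ref{prop:embed}. The images of $\theta(V_1)$ and $\theta(V_0)$ form a pair in (i) if $\TM$ outputs $1$, and a pair in (ii) if $\TM$ outputs $0$. Proposition \ref{prop:insep} gives the inseparability. The last claim follows since no homeomorphism conjugates the two elements of a pair in (i).
\end{proof}

\subsection{Periodicity and automaton groups}

\begin{theorem}\label{thm:per}
For every alphabet $A$ with $|A|\ge3$, periodicity of reversible cellular automata on $A^\NN$ is $\Sigma^0_1$-complete. This remains true for the elements of the group $\Gamma$ of Theorem \ref{thm:fg}, given as words in its generators.
\end{theorem}
\begin{proof}
Periodicity is recursively enumerable. By Proposition \ref{prop:tower}, $V_0$ has finite order if and only if $\TM$ halts. The embeddings used above are injective homomorphisms, so they preserve orders.
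\end{proof}

A \emph{Mealy automaton} is a finite transducer that writes one letter for each letter it reads. It is \emph{invertible} if every state acts as a permutation on the first letter. The states then act as bijections on infinite words and generate an \emph{automaton group}. In a \emph{reset} automaton the next state depends only on the letter read. The link between these groups and one-sided periodicity is due to Delacourt and Ollinger \cite{DO}. We include a proof of the form that we need.

\begin{corollary}\label{cor:groups}
It is undecidable whether an invertible Mealy automaton generates a finite group. This holds already for automata over a three-letter alphabet, and also for reset automata.
\end{corollary}
\begin{proof}
Let $F\in\Aut(A^\NN)$. Compute a common radius $r\geq1$ of $F$ and $F^{-1}$, and let $f:A^{r+1}\to A$ be the local rule of $F$. The two local rules also define mutually inverse automata on $A^\ZZ$.

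Consider the Mealy automaton with state set $A^r$ that, on reading $a$ in state $w$, writes $f(aw)$ and moves to the prefix of length $r$ of $aw$. It is invertible, since $f(aw)=f(a'w)$ with $a\neq a'$ would contradict the injectivity of $F$ on $A^\NN$. Let it read words $y=\cdots y_{-2}y_{-1}$ from right to left. State $w$ then acts by the map $\gamma_w$ that applies $f$ to $yw$ at every negative position. Let $H$ be the group generated by the maps $\gamma_w$. We show that $H$ is finite if and only if $F$ is periodic.

At positions $i<-r$, the map $\gamma_w^{\pm1}$ follows the local rule of $F^{\pm1}$. So a product of $k$ generators and inverses with exponent sum $s$ agrees with $F^s$ at all positions $i<-kr$. Fix one generator $\gamma$. If $F$ is not periodic, it follows that $\gamma$ has infinite order.

Suppose that $F^p=\id$ with $p\ge1$. Let $\Delta$ be generated by $\gamma^p$ and the elements $\gamma^{-t}(\gamma_w\gamma^{-1})\gamma^t$ for $t\in[0,p)$ and $w\in A^r$. These generators change no letter at a position $i<-2pr$, and the same holds for all of $\Delta$. The last $2pr$ letters of an image depend only on the last $2pr$ letters of the argument. Therefore $\Delta$ is finite. It is normalized by $\gamma$, contains $\gamma^p$, and generates $H$ together with $\gamma$. Hence $|H|\le p\,|\Delta|$.

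Theorem \ref{thm:per} with $|A|=3$ now gives the claim for three letters. For the last claim, first group the cells of $F$ into blocks of length $r$. This makes the radius equal to $1$ without affecting periodicity, and the Mealy automaton above is then a reset automaton.
\end{proof}

\section{Higher-dimensional case}\label{sec:high}

Cellular automata on $A^{\MM^d}$ are the continuous maps that commute with all $d$ coordinate shifts, and the notions of Section 2 extend to them. Jalonen and Kari proved their reversible theorem for $\ZZ^2$ by a separate construction, and noted that their method does not give the strong variant for $\NN^2$. Both cases follow from dimension one.

\begin{corollary}
Let $A$ and $\MM$ be as in Theorem \ref{thm:main}, and let $d\ge1$. The two sets of that theorem are recursively inseparable also for reversible cellular automata on $A^{\MM^d}$. Hence all problems in Corollary \ref{cor:problems} are undecidable for them.
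\end{corollary}
\begin{proof}
Apply a one-dimensional automaton separately on every line parallel to the first axis. This defines a computable homomorphism from $\Aut(A^\MM)$ to $\Aut(A^{\MM^d})$, so it preserves periodicity and strong conjugacy. The configurations that depend only on the first coordinate form a subsystem conjugate to the original automaton, so positive entropy is preserved as well.
\end{proof}

\section{Conclusion}

Conjugacy, being a factor and being a subsystem, in their weak and strong forms, are undecidable for reversible one-sided one-dimensional cellular automata over every alphabet of three or more letters. So are periodicity and having zero entropy. For strong conjugacy and periodicity we found the exact complexity.

We did not find the exact complexity of conjugacy by arbitrary homeomorphisms. This problem lies in $\Sigma^1_1$, and Salo \cite{Salo} suggested that it may be $\Sigma^1_1$-complete for reversible two-sided automata. Our conjugacies are built downwards from the top of a finite tower, so they are always cellular automata.

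\begin{question}
Is conjugacy of reversible one-sided cellular automata $\Sigma^1_1$-complete?
\end{question}

The irreversible pairs of Jalonen and Kari can be given a large entropy gap. In our construction, the lower bound on the entropy is divided by $T_n$ at each level. Theorem \ref{thm:main} therefore does not rule out approximating the entropy.

\begin{question}
Can the entropy of a reversible one-sided cellular automaton be computed to any given precision from its local rule?
\end{question}

Finally, three letters is optimal in Theorem \ref{thm:per}, but the same bound in Corollary \ref{cor:groups} may be an artifact of passing through cellular automata.

\begin{question}
Is the finiteness problem for automaton groups undecidable over a two-letter alphabet?
\end{question}

\end{document}
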